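\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\title{Global large solutions of the compressible Navier--Stokes equations with no-slip walls and large bulk viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
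\maketitle

\begin{abstract}
We consider the barotropic compressible Navier--Stokes equations in a smooth bounded planar domain with the no-slip boundary condition. For initial data of arbitrary size with density bounded away from zero, we prove that the strong solution exists for all time and tends to rest once the bulk viscosity $\nu$ exceeds a threshold. The threshold depends on the initial density only through its upper and lower bounds and the logarithm of a H\"older constant at the wall. This also yields global solutions with bounded density when the initial density is discontinuous in the interior. For solenoidal initial velocities, the solutions converge to the inhomogeneous incompressible flow at the rate $1/\nu$, and this rate is sharp.
\end{abstract}

\section{Introduction}
The barotropic Navier--Stokes system models a viscous compressible fluid through its density $\rho$ and velocity $u$. In a bounded planar domain $\Omega$ whose boundary $\Gamma$ is a solid wall, it reads
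\begin{equation}
\begin{gathered}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)-\Delta u-\nu\nabla\dv u+\nabla P(\rho)=0,\\
u|_\Gamma=0,\qquad(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{gathered}
\label{eq:cns}
\end{equation}
Here $P$ is an increasing pressure law, the shear viscosity has been scaled to one, and $\nu>0$ is the bulk viscosity. A large $\nu$ penalizes $\dv u$. The formal limit $\nu\to\infty$ is the inhomogeneous incompressible system, which is globally well posed in two dimensions.

One may therefore ask whether \eqref{eq:cns} has global regular solutions for large data when $\nu$ is large but finite. Danchin and Mucha showed that it does in the absence of boundaries. We prove that it also does at a no-slip wall, provided that there is no vacuum, and we determine the rate of convergence to the incompressible flow.

Finite-energy weak solutions exist for large data \cite{Lions,FNP}, but they are not known to be unique or to have bounded density. Under the no-slip condition, global regular solutions are known near equilibrium \cite{MN,Valli,DT}. Hoff's small solutions with discontinuous density \cite{Hoff} were carried over to a no-slip half-space by Perepelitsa \cite{Per}, and Fan and Li \cite{FL} allow interior vacuum and large oscillations if the energy is small. Large data have been reached in two dimensions by means of the bulk viscosity. Vaigant and Kazhikhov \cite{VK} let it grow with the density. Danchin and Mucha take it constant and large, in the plane \cite{DM17} and on the torus \cite{DM19b,DM23}; the paper \cite{DM23} admits merely bounded densities, including vacuum. Bounded domains with slip conditions are treated in \cite{WWZ,LX}. These large-data results rely on the fact that the effective viscous flux $(1+\nu)\dv u-P(\rho)$ can be recovered from a Poisson equation. A no-slip wall supplies no boundary condition for this equation, and to our knowledge the large-data problem has remained open in that case.

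Our approach comes from Lee's analysis \cite{Lee} of a linear poroviscoelastic system with vanishing storage coefficient $c_0$. Lee eliminates the displacement in favor of an operator $c_0I+M$, where $M$ maps pressure to dilation, and uses the inf--sup condition to invert it uniformly as $c_0\to0$. First-order rates then follow by testing the error with a backward problem. In \eqref{eq:cns} the number $1/\nu$ acts as a storage coefficient, and both devices apply. The new difficulty is that the density must be controlled pointwise over times of order $\nu$ and longer, while $M^{-1}$ contains a singular integral at the wall. We bound $M^{-1}$, with a logarithmic loss, in a seminorm that measures continuity only at the wall and at a scale that shrinks with the flow. We also use Hoff's estimate for the material acceleration \cite{Hoff}, the velocity splitting and logarithmic continuation argument of \cite{SWZ,SZ}, and Lions' compactness argument \cite{Lions}. The idea of requiring H\"older continuity of the density only at the boundary goes back to \cite{Per}.

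We obtain three results.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For positive $\rho_0\in W^{1,4}$ and $u_0\in H^2\cap H^1_0$ of any size, the strong solution is global and tends to rest if $\nu\ge C_*\log(2+K)$ (Theorem~\ref{thm:strong}). Here $K$ is a H\"older constant of $\rho_0$ at the points of $\Gamma$, and $C_*$ depends on the data only through $\inf\rho_0$, $\sup\rho_0$, and $\norm{\nabla u_0}_{L^2}$. No smallness of $\dv u_0$ is required.
\item Under a threshold of the same form, there is a global solution with bounded density for $u_0\in H^1_0$ and for densities that are merely measurable, with positive upper and lower bounds, away from the wall (Theorem~\ref{thm:rough}).
\item If $\dv u_0=0$, these solutions converge to the inhomogeneous incompressible flow at the rate $1/\nu$ in $L^2(0,T;L^2(\Omega))$, and the rate is sharp (Theorem~\ref{thm:rate} and Proposition~\ref{prop:sharp}). For comparison, the rate obtained in stronger norms in \cite{DM17} is $\nu^{-1/2}$.
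\end{enumerate}

Section~\ref{sec:setting} fixes the setting and estimates the pressure-to-dilation operator. Section~\ref{sec:apriori} contains the a priori bounds, and Section~\ref{sec:global} deduces global existence. The incompressible limit is the subject of Section~\ref{sec:limit}, and its sharpness is proved in Appendix~\ref{app:sharp}.

\section{Model problem and functional setting}\label{sec:setting}
\subsection{Notation and strong solutions}
Let $\Omega\subset\mathbb R^2$ be bounded and connected, with smooth boundary $\Gamma$. Put $d(x)=\operatorname{dist}(x,\Gamma)$ and $\Omega_R(y)=\Omega\cap B_R(y)$. We write $\norm\cdot_p$ for the norm of $L^p(\Omega)$, and $\norm\cdot$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$. The mean of $f$ over $\Omega$ is $\bar f$, the functions of mean zero form the subspace $L^2_0$, and $L^pX$ stands for $L^p(0,T;X)$. Finally,
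\[
(\nabla u)_{ij}=\partial_ju_i,\qquad\dot f=f_t+u\cdot\nabla f,\qquad\eps=1/\nu.
\]

\begin{assumption}[Pressure law and data]\label{ass:data}
The pressure satisfies $P\in C^2(0,\infty)$ and $P'>0$. For some $0<\rho_*\le\rho^*$, $A>0$, $K\ge0$, and $0<\alpha\le1/6$, the function $\rho_0:\overline\Omega\to[\rho_*,\rho^*]$ is measurable, $u_0\in H^1_0(\Omega)^2$, $\norm{\nabla u_0}\le A$, and
\begin{equation}
\abs{\rho_0(x)-\rho_0(y)}\le K\abs{x-y}^\alpha\qquad\text{for all }x\in\overline\Omega,\ y\in\Gamma.
\label{eq:wall}
\end{equation}
\end{assumption}
The restriction on $\alpha$ is harmless, since a H\"older exponent can always be lowered. Every $\rho_0\in W^{1,4}$ satisfies \eqref{eq:wall} with $K\le C\norm{\nabla\rho_0}_4$. So does, for some $K$, every bounded function that is constant near $\Gamma$.

Unless stated otherwise, the positive constants $C$ and $c$ depend only on $\Omega,P,\rho_*,\rho^*,\alpha$, and $A$. They are independent of $\nu$, $K$, and time. The phrase ``$\nu$ is large'' means $\nu\ge C$. We set
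\begin{equation*}
\kappa:=1+\nu\norm{\dv u_0}^2,\qquad\text{so that }\kappa\le C\nu\text{ for }\nu\ge1.
\end{equation*}

A \emph{strong solution} of \eqref{eq:cns} on $[0,T]$ is a solution with $\rho>0$ and
\begin{equation*}
\rho\in C([0,T];W^{1,4}),\qquad u\in C([0,T];H^2\cap H^1_0)\cap L^2W^{2,4},\qquad u_t\in L^2H^1_0.
\end{equation*}
We use the standard local theory; see \cite{CCK}, and \cite{SZ} for the planar case. If $\rho_0\in W^{1,4}$ is positive on $\overline\Omega$ and $u_0\in H^2\cap H^1_0$, then there is a unique strong solution on some interval $[0,T]$. For fixed $\nu$, the time $T$ is bounded below in terms of $\inf\rho_0$, $\norm{\rho_0}_{W^{1,4}}$, and $\norm{u_0}_{H^2}$.

\subsection{The pressure-to-dilation operator}
Consider the problem of finding $w\in H^1_0(\Omega)^2$ and $q\in L^2_0$ such that
\begin{equation}
-\Delta w+\nabla q=f,\qquad\dv w+\eps q=G,
\label{eq:stokes}
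\end{equation}
where $G\in L^2_0$. For $f=0$ it reduces to $(\eps I+M)q=G$, where $M=\dv\Delta_D^{-1}\nabla$ and $\Delta_D$ is the Dirichlet Laplacian. This is the operator of \cite{Lee} with storage $\eps$, acting here on pressures of mean zero.

\begin{lemma}[Uniform invertibility]\label{lem:stokes}
Let $p\in\{2,12/5,4\}$ and $m\in\{0,1\}$. For all sufficiently small $\eps\ge0$, all $f\in W^{m-1,p}$, and all $G\in W^{m,p}\cap L^2_0$, problem \eqref{eq:stokes} has a unique solution, and
\begin{equation*}
\norm w_{W^{m+1,p}}+\norm q_{W^{m,p}}\le C\bigl(\norm f_{W^{m-1,p}}+\norm G_{W^{m,p}}\bigr).
\end{equation*}
\end{lemma}
\begin{proof}
For $\eps=0$ this is the $L^p$ theory of the Stokes system \cite[Section~IV.6]{Galdi}. For small $\eps>0$, the map that sends $q'$ to the Stokes pressure with data $(f,G-\eps q')$ is therefore a contraction on $W^{m,p}\cap L^2_0$. Its fixed point gives the solution and the estimate. Testing the homogeneous problem with $w$ gives uniqueness.
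\end{proof}

We also need the scaled form of interior and boundary regularity for the Stokes system \cite[Sections~IV.4 and IV.5]{Galdi}. Let $y\in\overline\Omega$ and $R\le\diam\Omega$. Suppose that $w\in H^1_0(\Omega)^2$ and $q\in L^2(\Omega)$, that $\Delta w=\nabla q$ in $\Omega_R(y)$, and that $\dv w$ is constant there. Then
\begin{equation}
\sup_{\Omega_{R/2}(y)}\bigl(\abs{\nabla w}+\abs q+R\abs{\nabla q}\bigr)\le CR^{-1}\bigl(\norm{\nabla w}+\norm q\bigr).
\label{eq:local}
\end{equation}

\subsection{Estimates at the wall}
Put $\omega(s)=\min\{1,s^\alpha\}$. For $0<r\le1/2$ and $f\in C(\overline\Omega)$ define
\begin{equation*}
[f]_r:=\sup\Bigl\{\frac{\abs{f(x)-f(y)}}{\omega(\abs{x-y}/r)}:\ x\in\overline\Omega,\ y\in\Gamma,\ x\ne y\Bigr\}.
\end{equation*}
Since $W^{1,12/5}\subset C^{1/6}(\overline\Omega)$ and $\alpha\le1/6$, we have, uniformly in $r$,
\begin{equation}
\norm{f-\bar f}_\infty\le\max f-\min f\le2[f]_r,\qquad[f]_r\le C\norm f_{W^{1,12/5}}.
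\label{eq:seminorm}
\end{equation}

\begin{lemma}[Logarithmic bounds for $M^{-1}$]\label{lem:wall}
Let $G\in W^{1,4}\cap L^2_0$, and let $(w,q)$ solve \eqref{eq:stokes} with $f=0$ and $\eps=0$. There is $C_1=C_1(\Omega,\alpha)$ such that
\begin{equation}
[q]_r+\norm{w/d}_\infty\le C_1\log(1/r)\,[G]_r\qquad\text{for }0<r\le1/2.
\label{eq:wall-est}
\end{equation}
Moreover,
\begin{equation}
\norm{\nabla w}_\infty\le C+C\norm G_\infty\log\bigl(2+\norm G_{W^{1,4}}\bigr).
\label{eq:log-est}
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: a dyadic decomposition.} Fix $y\in\overline\Omega$, $s>0$, and $\gamma\in\mathbb R$, and put $R_j=2^{j+1}s$. Let $G_0$ be the restriction of $G-\gamma$ to $\Omega_{2R_0}(y)$. For $j\ge1$ let $G_j$ be its restriction to $\Omega_{2R_j}(y)\setminus\Omega_{R_j}(y)$, which vanishes if $R_j>\diam\Omega$. Extend each $G_j$ by zero and put $m_j=\norm{G_j}_\infty$.

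Let $(w_j,q_j)$ solve \eqref{eq:stokes} with $f=0$, $\eps=0$, and divergence $G_j-\bar G_j$. Then $w=\sum w_j$ and $q=\sum q_j$. Taking the divergence of $\Delta w_j=\nabla q_j$ shows that $h_j:=q_j-G_j+\bar G_j$ is harmonic in $\Omega$. Lemma~\ref{lem:stokes} gives
\begin{equation}
\norm{\nabla w_j}+\norm{q_j}+\norm{h_j}\le CR_jm_j,\qquad\norm{w_0}_{W^{1,4}}\le Cs^{1/2}m_0.
\label{eq:pieces}
\end{equation}
For $j\ge1$ we have $G_j=0$ in $\Omega_{R_j}(y)$, so \eqref{eq:local} yields
\begin{equation}
\abs{\nabla w_j}+\abs{h_j}+R_j\abs{\nabla h_j}\le Cm_j\qquad\text{in }\Omega_{2s}(y).
\label{eq:far}
\end{equation}

\emph{Step 2: proof of \eqref{eq:wall-est}.} Given $x\in\Omega$, take $s=d(x)$, a point $y\in\Gamma$ with $\abs{x-y}=s$, and $\gamma=G(y)$. Then $m_j\le[G]_r\,\omega(2R_j/r)$. We claim that, for all $j\ge0$,
\begin{equation*}
s^{-1}\abs{w_j(x)}+\abs{h_j(x)}+R_j\abs{\nabla h_j(x)}\le Cm_j.
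\end{equation*}
For $j\ge1$ this follows from \eqref{eq:far}, on integrating $\nabla w_j$ along the segment from $y$ to $x$. For $j=0$ it follows from \eqref{eq:pieces}, by the embedding $W^{1,4}\subset C^{1/2}$ and $w_0(y)=0$, and by the mean value property of $h_0$ in $B_s(x)$.

At most $C\log(1/r)$ nonzero pieces have $2R_j\ge r$, and the remaining bounds for $m_j$ form a geometric series. Hence
\[
\sum_jm_j\le C\log(1/r)[G]_r,\qquad\sum_j\frac{m_j}{R_j}\le Cr^{-\alpha}s^{\alpha-1}[G]_r,
\]
where the second bound uses $\alpha<1$. With $h=\sum h_j=q-G$ we obtain
\begin{equation*}
\norm{w/d}_\infty+\norm h_\infty\le C\log(1/r)[G]_r,\qquad\abs{\nabla h}\le Cr^{-\alpha}d^{\alpha-1}[G]_r.
\end{equation*}
In a smooth domain the gradient bound implies $\abs{h(x)-h(x')}\le C(\abs{x-x'}/r)^\alpha[G]_r$ for all $x,x'\in\overline\Omega$. Thus $[h]_r\le C\log(1/r)[G]_r$, and \eqref{eq:wall-est} follows from $q=G+h$.

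\emph{Step 3: proof of \eqref{eq:log-est}.} Take any $y\in\Omega$, $\gamma=0$, and $s=(2+\norm G_{W^{1,4}})^{-2}$. There are at most $C\log(1/s)$ nonzero pieces, and $m_j\le\norm G_\infty$. By \eqref{eq:pieces} for $j=0$ and \eqref{eq:far} for $j\ge1$, the mean of $\abs{\nabla w}$ over $\Omega_s(y)$ is at most $C\norm G_\infty\log(1/s)$. By Lemma~\ref{lem:stokes}, the oscillation of $\nabla w$ on $\Omega_s(y)$ is at most $Cs^{1/2}\norm G_{W^{1,4}}\le C$.
\end{proof}

\begin{remark}
On the torus $M=I$, so the harmonic function $h$ is absent. The function $h$ is what distinguishes the pointwise analysis of the density at a no-slip wall from that in \cite{DM23}.
\end{remark}

\section{Uniform estimates for strong solutions}\label{sec:apriori}
Throughout this section Assumption~\ref{ass:data} holds, $\nu$ is large, and $(\rho,u)$ is a strong solution on $[0,T]$.

\subsection{Splitting of the velocity}
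Put $g=P(\rho)-\overline{P(\rho)}$ and $q=g-\nu\dv u$. The momentum equation becomes
\begin{equation}
-\Delta u+\nabla q=-\rho\dot u,\qquad\dv u+\eps q=\eps g.
\label{eq:reform}
\end{equation}
Accordingly $(u,q)=(v,q_v)+(w,q_w)$, where $(v,q_v)$ solves \eqref{eq:stokes} with data $(-\rho\dot u,0)$ and $(w,q_w)$ solves it with data $(0,\eps g)$. In particular, $(\eps I+M)q_w=\eps g$. Let $I_*=[\rho_*/2,2\rho^*]$.

\begin{lemma}[The two parts of the velocity]\label{lem:split}
If $\rho$ takes values in $I_*$, then, for $p\in\{2,12/5,4\}$,
\begin{gather}
\norm v_{W^{2,p}}+\norm{q_v}_{W^{1,p}}\le C\norm{\dot u}_p,\qquad
\norm w_{W^{1,4}}+\norm{q_w}_4\le C\eps\norm g_\infty,
\label{eq:split}\\
\norm{\dot w}\le C\eps\norm{\nabla u}.
\label{eq:wdot}
\end{gather}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:stokes} gives \eqref{eq:split}, and hence $\norm{u\cdot\nabla w}\le\norm u_4\norm{\nabla w}_4\le C\eps\norm{\nabla u}$. We estimate $w_t$ by duality. For $f\in L^2$ let $(\phi,\pi)$ solve \eqref{eq:stokes} with data $(f,0)$, so that $\norm\pi_{H^1}\le C\norm f$. Then
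\[
-\Delta w_t-\nu\nabla\dv w_t=-\nabla g_t,\qquad-\Delta\phi-\nu\nabla\dv\phi=f,
\]
and therefore $(w_t,f)=(g_t,\dv\phi)=-\eps(P(\rho)_t,\pi)$. Since $P(\rho)_t=-\dv(Pu)+(P-\rho P')\dv u$, an integration by parts gives $\abs{(w_t,f)}\le C\eps\norm{\nabla u}\norm\pi_{H^1}$.
\end{proof}

We next introduce the quantities that control the density. Set $\ell=\log\rho$ and
\begin{equation*}
L(t)=\frac{\log(2+K)}\alpha+\int_0^t\norm{u/d}_\infty\dd s,\qquad r(t)=e^{-L(t)},\qquad Y(t)=[\ell(t)]_{r(t)}.
\end{equation*}
The functions $L$ and $Y$ are continuous, and $r\le1/2$. Since $Kr(0)^\alpha\le1$, condition \eqref{eq:wall} gives
\[
Y(0)\le Y_0:=\max\{\log(\rho^*/\rho_*),1/\rho_*\}.
\]
Choose $0<a_0\le a_1$ with $a_0\le sP'(s)\le a_1$ for $s\in I_*$, and put
\[
\eta=\frac{a_0\eps}4,\qquad\vartheta=\frac{a_0}{4a_1C_1}.
\]
In the rest of this section we work under the hypothesis
\begin{equation}
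\rho(t,\cdot)\in I_*,\qquad Y(t)\le2Y_0e^{-\eta t},\qquad\eps L(t)\le\vartheta\qquad\text{for }0\le t\le T.
\label{eq:H}
\end{equation}
It implies $[g]_r\le a_1Y$ and $\norm g_\infty\le Ce^{-\eta t}$. Apply \eqref{eq:wall-est} to $(w,q_w)$ with $G=\eps(g-q_w)$. Since $C_1\eps L\le1/4$, the term $[q_w]_r$ on the right can be absorbed, and
\begin{equation}
[q_w]_r+\norm{w/d}_\infty\le2C_1a_1\,\eps L\,Y\le\tfrac12a_0Y.
\label{eq:qw}
\end{equation}

\subsection{The velocity}
By Poincar\'e's inequality there is $c_1>0$ with $\norm{\nabla\phi}^2\ge4c_1\int\rho\abs\phi^2$ for $\phi\in H^1_0$ and $\rho\le2\rho^*$. We take $\nu$ so large that $4\eta\le c_1$, and define
\begin{equation*}
\EE=\norm{\nabla v}^2+\nu\norm{\dv v}^2,\qquad b(t)=e^{-c_1t}+\eps^2e^{-\eta t},\qquad J_t=[t,t+1]\cap[0,T].
\end{equation*}
Note that $b\le2$ and $b(t)\le Cb(t+1)$.

\begin{lemma}[Velocity estimates]\label{lem:velocity}
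Under \eqref{eq:H}, for $0\le t\le T$,
\begin{align}
\EE(t)+\int_{J_t}\norm{\dot u}^2\dd s&\le C\kappa\,b(t)^2,
\label{eq:E1}\\
\int_{J_t}\norm{\dot u}_{12/5}\dd s&\le C\nu^{3/4}b(t).
\label{eq:Lp}
\end{align}
\end{lemma}
\begin{proof}
\emph{Step 1: the $L^2$ norm of $v$.} By the definition of $v$ and by Lemma~\ref{lem:split},
\begin{equation}
\rho\dot v-\Delta v-\nu\nabla\dv v=-\rho\dot w,\qquad\norm{\dot w}\le C\eps\EE^{1/2}+C\eps^2e^{-\eta t}.
\label{eq:v}
\end{equation}
Test with $v$ and use the continuity equation. For large $\nu$ this gives
\[
\ddt\int\rho\abs v^2+\EE\le C\eps^4e^{-2\eta t}.
\]
Since $\norm{v(0)}\le C$ and $\EE\ge4c_1\int\rho\abs v^2$, we obtain
\begin{equation}
\norm{v(t)}^2+\int_{J_t}\EE\dd s\le Cb(t)^2.
\label{eq:E0}
\end{equation}

\emph{Step 2: the energy $\EE$.} Test \eqref{eq:v} with $v_t$ and use $\dot u=v_t+u\cdot\nabla v+\dot w$:
\[
\EE'+c\norm{\dot u}^2\le C\norm{u\cdot\nabla v}^2+C\norm{\dot w}^2.
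\]
Ladyzhenskaya's inequality, \eqref{eq:split}, and \eqref{eq:E0} give
\[
\norm{u\cdot\nabla v}^2\le C\norm u_4^2\,\EE^{1/2}\norm{\dot u},\qquad\norm u_4^4\le C\norm v^2\norm{\nabla v}^2+C\le C(1+\EE).
\]
By Young's inequality,
\begin{equation}
\EE'+c\norm{\dot u}^2\le C(1+\EE)\EE+Cb^2.
\label{eq:E-ode}
\end{equation}
By \eqref{eq:E0}, the coefficient $1+\EE$ has a bounded integral over every interval of length at most one. For $t\le1$ apply Gronwall's inequality on $[0,t]$, with $\EE(0)\le C\kappa$. For $t>1$ apply it on $[t',t]$, where $t'\in[t-1,t]$ is chosen by \eqref{eq:E0} so that $\EE(t')\le Cb(t)^2$. In both cases $\EE(t)\le C\kappa b(t)^2$. Integrating \eqref{eq:E-ode} over $J_t$ completes the proof of \eqref{eq:E1}.

\emph{Step 3: the acceleration.} Only a bound polynomial in $\nu$ is needed here. We have $\rho\dot u_i=\partial_j\Sigma_{ij}$ with $\Sigma=\nabla u+(\nu\dv u-P(\rho))I$, and
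\[
\partial_t\partial_j\Sigma_{ij}+\partial_k(u_k\partial_j\Sigma_{ij})=\partial_j\bigl(\dot\Sigma_{ij}+\Sigma_{ij}\dv u-\Sigma_{ik}\partial_ku_j\bigr).
\]
The material derivative of $\nabla u$ is $\nabla\dot u-(\nabla u)^2$, and that of $P(\rho)$ is $-\rho P'\dv u$. Hence
\[
(\rho\dot u)_t+\dv(\rho\dot u\otimes u)-\Delta\dot u-\nu\nabla\dv\dot u=\dv F,\qquad\abs F\le C\bigl(\nu\abs{\nabla u}^2+\abs{\nabla u}\bigr).
\]
For a strong solution, $\dot u\in L^2H^1_0$ and $F\in L^2L^2$. Moreover $\rho$ is positive, with $\rho\in L^\infty W^{1,4}$ and $\rho_t\in L^\infty L^4$. Thus $\sqrt\rho\,\dot u\in L^2H^1_0\cap H^1(0,T;H^{-1})$, and we may test with $\dot u$:
\begin{equation}
\ddt\int\rho\abs{\dot u}^2+\norm{\nabla\dot u}^2\le C\nu^2\norm{\nabla u}_4^4+C\norm{\nabla u}^2.
\label{eq:hoff}
\end{equation}
By \eqref{eq:split}, $\norm{\nabla u}_4^4\le C\EE\norm{\dot u}^2+Cb^2$. By \eqref{eq:E1} and $\kappa\le C\nu$, also $\norm{\nabla u}^2\le C\nu^2b^2$, and the integral of the right-hand side of \eqref{eq:hoff} over $J_t$ is at most $C\nu^4b(t)^2$. Multiplying \eqref{eq:hoff} by $s-t$ and integrating gives
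\[
\int_{J_t}(s-t)\norm{\nabla\dot u}^2\dd s\le C\nu^4b(t)^2.
\]
Finally, $\norm{\dot u}_{12/5}\le C\norm{\dot u}^{5/6}\norm{\nabla\dot u}^{1/6}$. H\"older's inequality in time yields
\[
\int_{J_t}\norm{\dot u}_{12/5}\dd s\le C(\nu b^2)^{5/12}(\nu^4b^2)^{1/12}\Bigl(\int_0^1s^{-1/6}\dd s\Bigr)^{1/2}\le C\nu^{3/4}b(t).\qedhere
\]
\end{proof}

\subsection{The density}
\begin{lemma}[Density estimates]\label{lem:density}
Put $\delta=\nu^{-1/4}+\nu^{-1}\log(2+K)$. Under \eqref{eq:H}, for $0\le t\le T$,
\begin{equation*}
Y(t)\le(Y_0+C\delta)e^{-\eta t},\qquad\eps L(t)\le C\delta,\qquad e^{-C\delta}\rho_*\le\rho(t,\cdot)\le e^{C\delta}\rho^*.
\end{equation*}
\end{lemma}
\begin{proof}
Let $k=\norm v_{W^{2,12/5}}+\norm{q_v}_{W^{1,12/5}}$. Sum \eqref{eq:Lp} over unit intervals, and use \eqref{eq:split}, $4\eta\le c_1$, and $\eps^2/\eta\le C$. This gives
\begin{equation}
\int_0^Tk\dd s\le C\nu^{3/4},\qquad\int_0^te^{-2\eta(t-s)}k(s)\dd s\le C\nu^{3/4}e^{-\eta t}.
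\label{eq:k}
\end{equation}
The flow of $u\in L^2W^{1,\infty}$ consists of homeomorphisms of $\overline\Omega$ that fix every point of $\Gamma$. Along each trajectory, \eqref{eq:reform} gives
\begin{equation}
\dot\ell=-\dv u=-\eps g+\eps q.
\label{eq:ell}
\end{equation}

\emph{Step 1: decay of $Y$.} Let $X(t)$ be a trajectory and $y\in\Gamma$, with $X(0)\ne y$. Since
\[
\abs{X'}\le\norm{u/d}_\infty\,d(X)\le L'\abs{X-y},
\]
the ratio $\abs{X(t)-y}/r(t)$ is nondecreasing. By \eqref{eq:ell} and the mean value theorem, $D(t)=\ell(t,X(t))-\ell(t,y)$ satisfies
\[
D'=-\eps a(t)D+\eps\bigl(q(t,X)-q(t,y)\bigr),\qquad a(t)\ge a_0.
\]
Apply Duhamel's formula and divide by $\omega(\abs{X(t)-y}/r(t))$, which is at least as large as its value at any earlier time. Taking the supremum over $X$ and $y$ gives
\[
Y(t)\le e^{-4\eta t}Y_0+\eps\int_0^te^{-4\eta(t-s)}[q(s)]_{r(s)}\dd s.
\]
By \eqref{eq:seminorm} and \eqref{eq:qw}, $\eps[q]_r\le C\eps k+2\eta Y$. Gronwall's inequality and \eqref{eq:k} yield
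\[
Y(t)\le e^{-2\eta t}Y_0+C\eps\int_0^te^{-2\eta(t-s)}k(s)\dd s\le(Y_0+C\nu^{-1/4})e^{-\eta t}.
\]

\emph{Step 2: the scale $r$.} Since $\norm{v/d}_\infty\le C\norm{\nabla v}_\infty\le Ck$, estimate \eqref{eq:qw} gives $L'\le Ck+C\eps YL$. This inequality is linear in $L$, and $\eps\int_0^TY\dd s\le C$ by \eqref{eq:H}. Hence $L\le C(L(0)+\nu^{3/4})$, that is, $\eps L\le C\delta$.

\emph{Step 3: pointwise bounds.} Both $q_v$ and $q_w$ have mean zero. By \eqref{eq:seminorm}, \eqref{eq:qw}, \eqref{eq:k}, and Step~2,
\[
\eps\int_0^T\norm q_\infty\dd s\le C\eps\int_0^Tk\dd s+C\eps L(T)\,\eps\int_0^TY\dd s\le C\delta.
\]
Put $B(t)=\log\rho^*+\eps\int_0^t\norm q_\infty\dd s$ and $z(t)=(\max\ell(t,\cdot)-B(t))_+$. Whenever $\ell>B$ on a trajectory, \eqref{eq:ell} gives
\[
\dot\ell-B'\le\eps\bigl(\overline{P(\rho)}-P(\rho)\bigr)\le\eps a_1(\max\ell-\ell)\le\eps a_1z.
\]
Thus $z(t)\le\eps a_1\int_0^tz\dd s$, and $z=0$. This proves the upper bound for $\rho$. The lower bound follows in the same way from $\min\ell$.
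\end{proof}

\section{Global existence}\label{sec:global}
\subsection{Strong solutions}
\begin{theorem}[Global strong solutions]\label{thm:strong}
There is $C_*=C_*(\Omega,P,\rho_*,\rho^*,\alpha,A)$ with the following property. Let Assumption~\ref{ass:data} hold, let $\rho_0\in W^{1,4}$ and $u_0\in H^2$, and suppose that
\begin{equation}
\nu\ge C_*\log(2+K).
\label{eq:threshold}
\end{equation}
Then \eqref{eq:cns} has a unique strong solution on $[0,T]$ for every $T>0$. For all $t\ge0$,
\begin{gather}
\tfrac12\rho_*\le\rho(t,\cdot)\le2\rho^*,\qquad\norm{\rho(t)-\bar\rho_0}_\infty\le Ce^{-ct/\nu},
\label{eq:main-rho}\\
\norm{\nabla u(t)}^2+\int_t^{t+1}\norm{\dot u}^2\dd s\le C\kappa e^{-ct}+C\nu^{-2}e^{-ct/\nu}.
\label{eq:main-u}
\end{gather}
\end{theorem}
\begin{proof}
Let $[0,T^*)$ be the maximal interval of existence. If $C_*$ is large, then $\nu$ is large and $\delta$ is as small as we wish. Consequently \eqref{eq:H} holds strictly at $t=0$, and by Lemma~\ref{lem:density} it holds strictly on every interval $[0,T]$ on which it holds. By continuity it holds for all $T<T^*$.

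The mean $\bar\rho_0$ is conserved and lies between $\min\rho$ and $\max\rho$. Hence \eqref{eq:H} and \eqref{eq:seminorm} give \eqref{eq:main-rho} on $[0,T^*)$. Estimates \eqref{eq:E1} and \eqref{eq:split} give \eqref{eq:main-u} once we know that $T^*=\infty$.

Suppose that $T^*<\infty$. In the rest of the proof, constants may depend on $\nu$, $T^*$, and all norms of the data. Since $\dot u(0)\in L^2$, integration of \eqref{eq:hoff} from $t=0$ gives $\dot u\in L^\infty(0,T^*;L^2)\cap L^2(0,T^*;H^1)$. By \eqref{eq:qw}, the function $\dv w=\eps(g-q_w)$ is bounded. By Lemma~\ref{lem:stokes}, $\norm w_{W^{2,4}}\le C\norm{\nabla\rho}_4$. With $Z=\log(2+\norm{\nabla\rho}_4)$, estimates \eqref{eq:split} and \eqref{eq:log-est} therefore give
\[
\norm{\nabla u}_\infty\le C(\norm{\dot u}_4+Z),\qquad\norm u_{W^{2,4}}\le C(\norm{\dot u}_4+\norm{\nabla\rho}_4).
\]
The differentiated continuity equation yields
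\[
\ddt\norm{\nabla\rho}_4\le C\norm{\nabla u}_\infty\norm{\nabla\rho}_4+C\norm u_{W^{2,4}}.
\]
Thus $Z'\le C(\norm{\dot u}_4+Z)$, and $Z$ is bounded on $[0,T^*)$. So is $\norm u_{H^2}\le C(\norm{\dot u}+\norm{\nabla\rho}_4)$. Since $\rho\ge\rho_*/2$, the local theory extends the solution beyond $T^*$, a contradiction.
\end{proof}

\subsection{Discontinuous densities}
\begin{theorem}[Global solutions with bounded density]\label{thm:rough}
Let Assumption~\ref{ass:data} hold and let $\nu\ge4C_*\log(2+K)$. Then \eqref{eq:cns} has a global solution in the sense of distributions that satisfies \eqref{eq:main-rho}, \eqref{eq:main-u}, and, for every $T>0$,
\begin{equation*}
\rho\in C([0,T];L^2),\qquad u\in L^\infty H^1_0\cap L^2W^{1,4},\qquad u_t\in L^2L^2.
\end{equation*}
\end{theorem}
\begin{proof}
\emph{Step 1: approximation.} Extend $\rho_0|_\Gamma$ to a function $\rho^\sharp:\mathbb R^2\to[\rho_*,\rho^*]$ that is $\alpha$-H\"older with constant $K$. By \eqref{eq:wall}, $\abs{\rho_0-\rho^\sharp}\le2Kd^\alpha$ in $\Omega$. Let $\rho_0^n$ be the mollification at scale $1/n$ of the function that equals $\rho_0$ on $\{x\in\Omega:d(x)>2/n\}$ and $\rho^\sharp$ elsewhere.

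In $\Omega$, the difference between $\rho_0^n$ and the mollification of $\rho^\sharp$ vanishes where $d<1/n$ and is at most $4Kd^\alpha$ everywhere. Hence $\rho_0^n$ satisfies \eqref{eq:wall} with the constant $5K$. It also takes values in $[\rho_*,\rho^*]$ and tends to $\rho_0$ in $L^2$. Choose $u_0^n\in C_c^\infty(\Omega)^2$ with $u_0^n\to u_0$ in $H^1$ and $\norm{\nabla u_0^n}\le A$. Since $\log(2+5K)\le4\log(2+K)$, Theorem~\ref{thm:strong} gives global solutions $(\rho^n,u^n)$.

By \eqref{eq:main-u} and \eqref{eq:split}, $u^n$ is bounded in $L^\infty H^1_0\cap L^2W^{1,4}$, and $u^n_t=\dot u^n-u^n\cdot\nabla u^n$ is bounded in $L^2L^2$. Along a subsequence, for every $T$,
\[
u^n\to u\ \text{ in }C([0,T];L^4),\qquad\rho^n\to\rho\ \text{ in }C([0,T];H^{-1}).
\]
The limit solves the continuity equation and inherits all the bounds. It remains to prove that $\rho^n$ converges strongly, which identifies the pressure.

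\emph{Step 2: compactness of the density.} We follow \cite{Lions} and denote weak limits along a further subsequence by $\langle\cdot\rangle$. The function $F^n=(1+\nu)\dv u^n-P(\rho^n)$ is bounded in $L^2L^2$ and satisfies $\Delta F^n=\dv(\rho^n\dot u^n)$. It is therefore bounded in $L^2H^1_{\rm loc}$, so that $\langle\rho F\rangle=\rho\langle F\rangle$. Since $P$ is increasing,
\[
(1+\nu)\bigl(\langle\rho\dv u\rangle-\rho\dv u\bigr)=\langle\rho P\rangle-\rho\langle P\rangle\ge0\qquad\text{a.e.}
\]
A bounded solution of the continuity equation with velocity in $L^2H^1_0$ is renormalized and belongs to $C([0,T];L^2)$ \cite{DL}. In particular, $\ddt\int\rho\log\rho=-\int\rho\dv u$, and the same holds for $\rho^n$. It follows that
\[
\lim_n\int\rho^n(t)\log\rho^n(t)\le\int\rho(t)\log\rho(t)\qquad\text{for every }t.
\]
The function $s\log s$ is uniformly convex on $I_*$, so $\rho^n(t)\to\rho(t)$ in $L^2$.
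\end{proof}

\section{The incompressible limit}\label{sec:limit}
In this section Assumption~\ref{ass:data} holds, $\dv u_0=0$, and $T>0$ is fixed. Constants $C_T$ may depend on $T$ and the data, but not on $\nu$. The limit problem is
\begin{equation}
\hat\rho_t+\dv(\hat\rho\hat u)=0,\qquad\hat\rho\hat a-\Delta\hat u+\nabla\hat\pi=0,\qquad\dv\hat u=0,\qquad\hat a:=\hat u_t+\hat u\cdot\nabla\hat u,
\label{eq:ins}
\end{equation}
with $\hat u|_\Gamma=0$ and initial data $(\rho_0,u_0)$. Danchin and Mucha \cite{DM19a} proved that it has a unique global solution with $\rho_*\le\hat\rho\le\rho^*$, $\norm{\hat\rho(t)}=\norm{\rho_0}$, and
\begin{equation*}
\hat u\in L^\infty H^1_0\cap L^2H^2,\qquad\hat u_t,\ \nabla\hat\pi\in L^2L^2,\qquad\sqrt t\,\hat u\in L^2W^{2,4},\qquad\sqrt t\,\hat u_t\in L^2H^1.
\end{equation*}
Since $\norm{\nabla\hat u}_\infty\le C\norm{\hat u}_{H^2}^{1/2}\norm{\hat u}_{W^{2,4}}^{1/2}$ and $\norm{\hat u\cdot\nabla\hat u}_{H^1}\le C\norm{\hat u}_{H^1}\norm{\hat u}_{W^{2,4}}$, these properties imply
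\begin{equation}
\nabla\hat u\in L^1L^\infty,\qquad\sqrt t\,\hat a\in L^2H^1.
\label{eq:hat}
\end{equation}

Let $(\rho,u)$ be a solution given by Theorem~\ref{thm:strong} or \ref{thm:rough}. The splitting $u=v+w$ and the bounds \eqref{eq:split} apply in both cases. Since $\kappa=1$, estimates \eqref{eq:main-u} and \eqref{eq:split} and the identity $\nu\dv u=g-q$ give
\begin{equation}
\norm u_{L^\infty H^1}+\norm{u_t}_{L^2L^2}+\norm v_{L^2H^2}+\nu\norm w_{L^\infty H^1}+\nu\norm{\dv u}_{L^2L^2}\le C_T.
\label{eq:uniform}
\end{equation}

\subsection{The adjoint problem}
\begin{lemma}[Backward Stokes problem]\label{lem:adjoint}
Let $0<\tau\le T$ and $f\in L^2(0,\tau;L^2)$. The problem
\begin{equation}
-\rho\dot\phi+\rho(\nabla\hat u)^\top\phi-\Delta\phi+\nabla\pi=f,\qquad\dv\phi=0,\qquad\phi|_\Gamma=0,\qquad\phi(\tau)=0
\label{eq:adjoint}
\end{equation}
has a solution with
\begin{equation*}
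\int_0^\tau\bigl(\norm{\phi_t}^2+\norm\phi_{H^2}^2+\norm\pi_{H^1}^2\bigr)\dd t\le C_T\int_0^\tau\norm f^2\dd t.
\end{equation*}
\end{lemma}
\begin{proof}
Use the Galerkin method with the eigenfunctions of the Stokes operator $\mathcal A$. Put $f_1=f+\rho u\cdot\nabla\phi-\rho(\nabla\hat u)^\top\phi$. Testing with $-\phi_t$ and with $\mathcal A\phi$, and using $\rho\in I_*$, gives
\[
-\ddt\norm{\nabla\phi}^2+c\norm{\phi_t}^2+c\norm\phi_{H^2}^2\le C\norm{f_1}^2.
\]
Moreover,
\[
\norm{f_1}^2\le C\norm f^2+C\norm u_4^2\norm{\nabla\phi}\norm\phi_{H^2}+C\norm{\nabla\hat u}_4^2\norm{\nabla\phi}^2.
\]
The function $\norm u_4^4+\norm{\nabla\hat u}_4^2$ is bounded in $L^1(0,T)$ independently of $\nu$. Young's inequality and the backward Gronwall inequality give the bounds for $\phi$, which pass to the limit. The equation then gives a pressure of mean zero with the stated bound.
\end{proof}

\subsection{First-order convergence}
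\begin{theorem}[Rate of the incompressible limit]\label{thm:rate}
Let Assumption~\ref{ass:data} hold with $\dv u_0=0$. The solutions of Theorems~\ref{thm:strong} and \ref{thm:rough} satisfy
\begin{equation}
\norm{u-\hat u}_{L^2L^2}+\norm{\rho-\hat\rho}_{L^\infty(H^1)^*}\le C_T\,\nu^{-1}.
\label{eq:rate}
\end{equation}
In the energy norm,
\begin{equation}
\norm{u-\hat u}_{L^\infty L^2}+\norm{u-\hat u}_{L^2H^1}\le C_T\,\nu^{-1/2}.
\label{eq:energy-rate}
\end{equation}
\end{theorem}
\begin{proof}
Put $e=u-\hat u$, $\theta=\rho-\hat\rho$, and $N(t)=\norm e_{L^2(0,t;L^2)}$. Both $e$ and $\theta$ vanish at $t=0$, and subtraction of the equations gives
\begin{align}
\theta_t+\dv(\theta\hat u)&=-\dv(\rho e),
\label{eq:theta}\\
\rho\dot e+\rho e\cdot\nabla\hat u-\Delta e+\nabla(q-\hat\pi)&=-\theta\hat a.
\label{eq:e}
\end{align}

\emph{Step 1: the density error.} For $\chi\in H^1$ let $\psi$ solve $\psi_s+\hat u\cdot\nabla\psi=0$ on $(0,t)$ with $\psi(t)=\chi$. By \eqref{eq:hat}, $\norm{\nabla\psi(s)}\le C_T\norm{\nabla\chi}$. Testing \eqref{eq:theta} with $\psi$ gives $(\theta(t),\chi)=\int_0^t(\rho e,\nabla\psi)\dd s$. Hence
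\begin{equation}
\norm{\theta(t)}_{(H^1)^*}\le C_T\sqrt t\,N(t).
\label{eq:theta-est}
\end{equation}

\emph{Step 2: the velocity error by duality.} Let $(\phi,\pi)$ solve \eqref{eq:adjoint} with $f=e$. The function $e\cdot\phi$ vanishes at $t=0$ and $t=\tau$. Testing the continuity equation for $\rho$ with it gives
\[
\int_0^\tau(\rho\dot e,\phi)\dd t=-\int_0^\tau(\rho e,\dot\phi)\dd t.
\]
Now test \eqref{eq:adjoint} with $e$ and \eqref{eq:e} with $\phi$, and subtract. The pressure in \eqref{eq:e} drops out because $\dv\phi=0$. Since $\dv e=\dv u$, we obtain the identity
\begin{equation*}
N(\tau)^2=-\int_0^\tau(\pi,\dv u)\dd t-\int_0^\tau(\theta,\hat a\cdot\phi)\dd t.
\end{equation*}
By Lemma~\ref{lem:adjoint} and \eqref{eq:uniform}, the first term is at most $C_T\eps N(\tau)$. For the second we use $\norm{\hat a\cdot\phi}_{H^1}\le C\norm{\hat a}_{H^1}\norm\phi_{H^2}$, together with \eqref{eq:theta-est} and Lemma~\ref{lem:adjoint}. This bounds it by
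\[
C_TN(\tau)\Bigl(\int_0^\tau t\norm{\hat a}_{H^1}^2N(t)^2\dd t\Bigr)^{1/2}.
\]
Therefore
\[
N(\tau)^2\le C_T\eps^2+C_T\int_0^\tau t\norm{\hat a}_{H^1}^2N(t)^2\dd t\qquad\text{for }0<\tau\le T.
\]
By \eqref{eq:hat} and Gronwall's inequality, $N(T)\le C_T\eps$. With \eqref{eq:theta-est} this proves \eqref{eq:rate}.

\emph{Step 3: the energy norm.} We have $\norm{e(t)}^2\le2\norm e_{L^2L^2}\norm{e_t}_{L^2L^2}$. Also $e=(v-\hat u)+w$ and $\norm{\nabla(v-\hat u)}^2\le\norm{e-w}\,\norm{\Delta(v-\hat u)}$. Thus \eqref{eq:energy-rate} follows from \eqref{eq:rate} and \eqref{eq:uniform}.
\end{proof}

\begin{proposition}[Sharpness of the first-order rate]\label{prop:sharp}
In the setting of Theorem~\ref{thm:rate}, suppose that $\nabla P(\hat\rho)\ne\nabla\hat\pi$ as distributions on $(0,T)\times\Omega$. Then
\[
\liminf_{\nu\to\infty}\nu\norm{u-\hat u}_{L^2L^2}>0.
\]
The hypothesis holds, for example, if $u_0=0$ and $\rho_0$ is not a.e.\ constant.
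\end{proposition}
The proof is deferred to Appendix~\ref{app:sharp}.

\section{Conclusion}
In a smooth bounded planar domain with no-slip walls, a sufficiently large bulk viscosity prevents singularities for initial data of any size without vacuum. The wall acts on the density through the harmonic part of $M^{-1}$. Its size relative to the pressure damping is at most of order $\nu^{-1}\log(1/r)$, where $r$ is the scale on which the density is continuous at the wall. The flow reduces this scale, but $\log(1/r)$ remains of order at most $\log(2+K)+\nu^{3/4}$ for all time. A backward Stokes problem then gives the sharp rate $1/\nu$ for the incompressible limit.

Several questions are not settled here. The lower bound for the density is used for the uniform decay in Lemma~\ref{lem:density}, so vacuum is excluded, in contrast to the periodic result \cite{DM23}. We do not prove uniqueness for the solutions of Theorem~\ref{thm:rough}, and we do not claim that the logarithm in \eqref{eq:threshold} is optimal.

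\appendix
\section{Proof of the sharpness result}\label{app:sharp}
\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
By \eqref{eq:rate} and the uniform bound for $\rho$, we have $\rho(t)\rightharpoonup\hat\rho(t)$ in $L^2$ as $\nu\to\infty$. By renormalization and \eqref{eq:uniform},
\[
\norm{\rho(t)}^2=\norm{\rho_0}^2-\int_0^t\!\!\int_\Omega\rho^2\dv u\dd x\dd s\longrightarrow\norm{\rho_0}^2=\norm{\hat\rho(t)}^2.
\]
Hence $\rho\to\hat\rho$ strongly in $L^2L^2$, and $u\to\hat u$ in the same space. The momentum equation can be written as
\[
\nu\nabla\dv(u-\hat u)=(\rho u)_t+\dv(\rho u\otimes u)-\Delta u+\nabla P(\rho).
\]
By \eqref{eq:ins}, the right-hand side tends to $\nabla P(\hat\rho)-\nabla\hat\pi$ in the sense of distributions. If $\nu\norm{u-\hat u}_{L^2L^2}$ tended to zero along a subsequence, this limit would vanish, contrary to the hypothesis.

If $u_0=0$, then $\hat u=0$, $\nabla\hat\pi=0$, and $\hat\rho=\rho_0$. Since $P$ is strictly increasing, $\nabla P(\rho_0)\ne0$ unless $\rho_0$ is a.e.\ constant.
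\end{proof}

\end{document}
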